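# Finding a Real Zero of a Polynomial System in Average Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm which, on a system of $n$ real polynomial equations in $n$ unknowns, either returns an approximate real zero or establishes that there is none. Its average cost on Gaussian data is polynomial in the size of the data, whatever the degrees. This answers the real version of Smale's 17th problem. It follows that emptiness of basic semialgebraic subsets of $\mathbb R^n$ given by at most $n$ nonlinear conditions is decidable in average polynomial time.

## 1 Introduction

The first question to ask about a set defined by real polynomial equations and inequalities is whether it has a point. Symbolic algorithms answer it in time exponential in the number of variables [1]. Numerical grid methods, introduced by Cucker and Smale [9], compute much more. Bürgisser, Cucker and Lairez [7] obtained all the homology groups in exponential time, after discarding an exponentially small set of Gaussian data. Neither approach uses the randomness of the data to go below exponential time.

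Over the complex numbers this can be done. Smale's 17th problem [19] asks for an algorithm that finds an approximate zero of a square system in average polynomial time. Beltrán and Pardo [2] gave a randomized one, Bürgisser and Cucker [6] a deterministic one of nearly polynomial cost, and Lairez [12] a deterministic one of polynomial cost. Smale also raised the question for real systems. There, path following breaks down, because the ill-posed systems form a hypersurface on which real zeros disappear.

The closest earlier work is by Montanari and Subag [15]. They find a real zero in polynomial time, with high probability, when about $\sqrt{n\log n}$ of the $n$ equations are removed, or when the largest degree exceeds roughly $n^2$. An average bound for square systems meets a further difficulty. A real system may have no zero, and the general methods that detect this take exponential time. So both the absence of zeros and the failure of the search must be extremely rare. The bound available for the former was $O(n^{-1/2})$ [21].

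**Main result.** Let $\mathcal H_{\boldsymbol d}$ be the space of systems $F=(f_1,\dots,f_n)$ of real forms in $n+1$ variables, of degrees $d_1,\dots,d_n$. Put $D=\max d_l$ and $N=\dim\mathcal H_{\boldsymbol d}$. A system is *Gaussian* if it is a standard Gaussian vector for the Weyl inner product. As in [7], algorithms are Blum–Shub–Smale machines with square roots. A point $x\in\mathbb S^n$ is an *approximate zero* if Newton's iteration on $x+x^\perp$, started at $x$, converges quadratically to a zero.

**Theorem 1.1.** *There is a deterministic algorithm* RealZero *that, given $F\in\mathcal H_{\boldsymbol d}$, returns an approximate zero in $\mathbb S^n$ or reports that $F$ has no zero in $\mathbb S^n$. It never errs, and it halts for almost all $F$. For Gaussian $F$:*

1. *its expected cost is $N^{O(1)}$, with an absolute exponent;*
2. *for every $A$, if $2\le d_l\le n^2$ and $n$ is large enough, then $F$ has a real zero with probability at least $1-n^{-An}$.*

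**Corollary 1.2.** *Consider basic semialgebraic subsets of $\mathbb R^n$ given by $q$ equations and $s$ inequalities of degrees at least $2$, with $q+s\le n$. Their emptiness can be decided deterministically, outside a null set of data, in average polynomial time for the Gaussian measure of* [7].

No set of positive measure is discarded in these statements. On the other hand, the constants are large, and we make no claim about finite precision.

**Overview.** We move along $O(\log n)$ mutually orthogonal steps. Each is a regularized Newton step that cancels a random part of the residual. It cannot act in the directions where the Jacobian is nearly singular. But the nonlinear terms keep changing those directions, so the residual decreases geometrically (§3).

Orthogonality keeps the unexplored terms Gaussian (§2). It also uses up one variable per step, so the descent stops short of a zero. In §4 we recover the lost variables, using an $\alpha$-estimate in norms adapted to the Jacobian. This gives polynomial cost with a superpolynomially small probability of failure. In §5 we show that cost $n^{O(k)}$ brings this probability down to about $e^{-k^{7/4}}$, which makes the expected cost summable. In §6 we assemble the algorithm.

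Several ideas come from elsewhere. Orthogonal increments are used by Subag [20], and iterated Gaussian conditioning by Bolthausen [4]. Lemma 2.3 is a crude local law of the kind proved in [13]. Lemma 5.2 is in the spirit of the measure decompositions in [10]. Drawing random bits from the input is due to Lairez [12].

## 2 Gaussian systems along orthogonal paths

Until §6 we assume that $2\le d_l\le n^2$ and that $n$ is large. Algorithms may draw Gaussian numbers. A trial stops with failure if an operation is undefined or a polynomial time limit is exceeded. We write $|\cdot|$ for Euclidean norms and $c,C$ for positive constants, and $a\asymp b$ means $cb\le a\le Cb$. We mostly work with $\Phi=(f_l/d_l)_l$.

### 2.1 Tools

Besides Gaussian concentration and isoperimetry [14], we use the following standard facts. Here $G$ is a matrix with independent standard Gaussian entries.

- **(G1)** If $X\sim N(0,\Gamma)$, then $\big||X|^2-\operatorname{tr}\Gamma\big|\le\frac14\operatorname{tr}\Gamma+Cs\|\Gamma\|$ with probability $1-2e^{-s}$. For every $b$, $\operatorname{Prob}(|X+b|^2\le\varepsilon\operatorname{tr}\Gamma)\le(e\varepsilon)^{\operatorname{tr}\Gamma/2\|\Gamma\|}$.
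- **(G2)** If $G$ is $a\times b$ with $a\ge b$, then $\sigma_{\min}(G)\le\varepsilon(a-b+1)/\sqrt a$ has probability at most $(C\varepsilon)^{a-b+1}$ [8]. With probability $1-e^{-s^2/2}$, we have $\|XGY\|\le\|X\|_F\|Y\|+\|X\|\|Y\|_F+s\|X\|\|Y\|$ [14].
- **(G3)** If $J=J_0+GX$ is almost surely invertible, then $\operatorname{Prob}(|XJ^{-1}b|\ge s|b|)\le1/s$. As in [17], rotate $b$ onto the first axis and condition on the other rows.
- **(G4)** Let $X,X'$ be standard Gaussian vectors whose coordinate pairs are independent and jointly Gaussian, with correlations in $[-\rho,\rho]$. If events for $X$ and for $X'$ have probabilities $a$ and $a'$, then their intersection has probability between $(aa')^{1/(1-\rho)}$ and $(aa')^{1/(1+\rho)}$ [5, 16].
- **(G5)** With probability $1-e^{-s^2/2}$, $\sup_{|x|\le1}|F(x)|\le C\sqrt{n\log D}+s$ (see [15]). On the unit ball of a Hilbert space, a polynomial map $P$ of degree at most $D$ satisfies $\sup\|\mathrm DP\|\le D^2\sup\|P\|$ [11].

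Outputs are certified by a subroutine **Refine**$(F,x)$. It performs $N$ Newton iterations on $x+x^\perp$ and normalizes the result. It accepts if $D^{3/2}\mu_{\rm proj}^2|F|/\|F\|$ is below a small constant at that point. An accepted point is an approximate zero [7, §§3.1, 4.1].

Smale's $\alpha$-theorem [18] holds for arbitrary norms. Hence Refine accepts if $\|F\|$ and $\|\mathrm DF(x)|_{x^\perp}^{-1}\|$ are $N^{O(1)}$, and $\alpha\le1/100$ at $x$ for some norms within a factor $N^{O(1)}$ of the Euclidean ones.

### 2.2 Paths

Let $\Phi$ have $q\le n$ rows and be defined on a space $\mathcal E$ of dimension $p+1$, with $n/2\le p\le n$. A *path* starts at a uniformly random unit vector $x_0$ and makes $T$ steps $x_{j+1}=x_j+v_j$. The step $v_j$ is orthogonal to $E_j=\operatorname{span}(x_0,v_0,\dots,v_{j-1})$. The point may be rescaled between steps. Put $e_j=v_j/|v_j|$ and $E=E_T$. The complements $E_j^\perp$ are taken in $\mathcal E$.

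Each row becomes *active* at a prescribed step, and $I_j$ is the projection onto the rows active at step $j$. The step $v_j$ may depend on independent random data, and on the terms of the active rows that have degree at most one in $E_j^\perp$.

By orthogonal invariance, all other terms remain independent Gaussians. In particular $\Phi|_{E^\perp}$ is again Gaussian, so a new path can be started in $E^\perp$.

We identify points of $E$ with their coordinates in the frame $(x_0,e_0,\dots,e_{T-1})$, and $x_0^\perp$ with $\mathbb R^p$. We write $x_{|j}$ for the projection of $x$ onto $E_j$.

**Lemma 2.1.** *On an enlarged probability space there is a Gaussian system $\hat\Phi$ on $\mathbb R^{T+1}\oplus\mathbb R^p$, normalized like $\Phi$ and independent of the other random data, with the following property. Put $\hat A(x)=\partial_w\hat\Phi(x,0)$. Then for $x\in E$ and $w\in E^\perp$,*
$$\Phi(x+w)=\hat\Phi^\circ(x,w)+\sum_j\langle x,e_j\rangle\,I_j\hat A(x_{|j})e_j.\tag{1}$$
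*Here $\hat\Phi^\circ$ is obtained from $\hat\Phi$ by deleting, in the rows active at step $j$, the monomials in $x_0,e_0,\dots,e_j$ that are linear in $e_j$.*

*Proof.* We build $\hat\Phi$ step by step. Once $e_j$ is chosen, the terms linear in $e_j$ and otherwise in $E_j$ are already known in the active rows. They form the $j$th summand. The other terms that now have degree at most one in $E_{j+1}^\perp$, and were not seen before, are independent Gaussians. They define the corresponding coefficients of $\hat\Phi$, except in the directions $w\in E_{j+1}$, where we supply new independent Gaussians. Inactive rows, and the terms unexplored at the end, are treated in the same way. ∎

Put $r_j=I_j\Phi(x_j)$ and $A_j=I_j\hat A(x_j)|_{E_j^\perp}$. While the active rows stay the same,
$$r_{j+1}=r_j+A_jv_j+y_j,\qquad A_{j+1}=(A_j+Y_j)|_{E_{j+1}^\perp}.\tag{2}$$
Given the past and $v_j$, the entries of $y_j$ and $Y_j$ are independent centered Gaussians. Suppose $1\le|x|^{2d_l}\le2$ along the step. The identity $\mathbb E f_l(x)f_l(x')=\langle x,x'\rangle^{d_l}$ then shows that their variances lie in $[\frac14|v_j|^4,|v_j|^4]$ and $[\frac12|v_j|^2,2|v_j|^2]$ respectively.

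### 2.3 Small singular values

The quantity $\mathcal N_A(\eta)=\eta^2\operatorname{tr}(A^TA+\eta^2I)^{-1}$ is a smoothed count of the singular values below $\eta$. By interlacing, it changes by at most one when a row or a column is removed.

**Lemma 2.2.** *Let $A$ be $q\times p$ with independent rows $a_l\sim N(0,I/d_l)$. Put*
$$K=K(s)=(p-q)_++\sum_l\min(1,d_ls),$$
*and suppose $K\ge C(\log n+(q-p)_+)$. With probability $1-e^{-cK}$,*
$$\mathcal N_A(\eta)\ge\eta^2/s\ \text{ if }\eta^2\le csK,\qquad \mathcal N_A(\eta)\le\eta^2/s\ \text{ if }\eta^2\ge CsK.$$
*On the same event, this holds for all restrictions and projections of $A$ of codimension at most $cK$.*

*Proof.* Let $R_l=(A^TA-a_la_l^T+\eta^2I)^{-1}$. Then $\mathcal N_A\le\eta^2\operatorname{tr}R_l\le\mathcal N_A+1$, and
$$\mathcal N_A=p-q+\sum_l(1+a_l^TR_la_l)^{-1}.$$
Let $\eta^2=CsK$. If $\mathcal N_A\ge CK/2$, then (G1) gives $a_l^TR_la_l\ge1/(8sd_l)$ for all $l$. Hence $\mathcal N_A\le8K$, a contradiction.

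Let $\eta^2=csK$. If $\mathcal N_A\le3cK$, then (G1) gives $a_l^TR_la_l\le C'/(sd_l)$ with $C'$ absolute. Hence $\mathcal N_A\ge K/(1+C')-(q-p)_+$, a contradiction for small $c$. Monotonicity and interlacing give the rest. ∎

For $p\le q=n$ put $\nu^2=\sum d_l$. Since $K(s)=\nu^2s$ for $s\le1/D$, we obtain
$$\mathcal N_A(\eta)\asymp\nu\eta\tag{3}$$
for $C(\log n+n-p)\le\nu\eta\le cn/D$. The upper bound also holds for larger $\eta$. Well inside a range where (3) holds, the number of singular values below $\eta$ is $\asymp\nu\eta$.

The next lemma shows that noise carries (3) down to smaller scales.

**Lemma 2.3.** *Let the numbers of rows and columns of $M$ differ by at most $k$, with $k$ large. Let $Y$ have independent centered Gaussian columns with a common covariance $\asymp\tau I$, where $\nu^2\tau\ge k^3$. Suppose $M$ satisfies (3) on $[\nu\tau/k,k\nu\tau]$. Then, outside an event of probability $(\nu^2\tau)^2e^{-k}$, the following holds: if $M+Y$ satisfies (3) at $\nu\tau/k$, it does so on $[Ck/\nu,\nu\tau/k]$.*

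*Proof.* Multiplying on the left by a well-conditioned matrix, we may assume the covariance is $\tau I$. Put $M'=M+Y$, $\mathcal N=\mathcal N_{M'}(\eta)$ and $P=\eta^2(M'M'^T+\eta^2I)^{-1}$. We proceed by halving $\eta$. Each halving divides $\mathcal N$ by at most $4$, so we may assume $\mathcal N\ge C'k$. Then $\operatorname{tr}P\asymp\mathcal N$.

Let $(\sigma,u,v)$ be a singular triple of $M$. Then $u^TPu=(1+a^TRa)^{-1}$, where $a=\sigma v+Y^Tu$ and $R$ is formed as above without the row $u$. Apply (G1) to $Y^Tu$, and to the column $Yv$ in the Schur complement formula for $v^TRv$. Except with probability $Ce^{-k}$, this gives
$$c\tau\mathcal N/\eta^2\le a^TRa\le C\tau\mathcal N/\eta^2+C\sigma^2/(\tau\mathcal N).$$
We use these bounds for the $O(\nu^2\tau)$ triples with $\sigma=O(\nu\tau)$.

We also have $u^TPu=\min_w(|u-M'w|^2+\eta^2|w|^2)$. Restricting to $w\in v/\sigma+v^\perp$ gives
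$$u^TPu\le\sigma^{-2}\big(\eta^2+(Yv)^TP_vYv\big),$$
where $P_v$ is formed without the column $v$. By (G1), the quadratic form exceeds $2\tau\operatorname{tr}P_v$ by at most $\tau$ times a variable with exponential tails. By Jensen's inequality, weighted averages of these variables have exponential tails too.

Now sum over $u$, using the last bound for $\sigma>C_1\nu\tau$. There $\sum\sigma^{-2}\le C/(C_1\tau)$, so
$$\mathcal N\le CC_1\nu^2\eta^2/\mathcal N+(C/C_1)(\eta^2/\tau+\mathcal N).$$
For large $C_1$ this gives $\mathcal N\le C\nu\eta$.

Summing instead over $\sigma\le c_1\nu\tau$ gives
$$\mathcal N+C\tau\mathcal N^2/\eta^2+Cc_1^2\nu^2\tau\ge cc_1\nu^2\tau.$$
For small $c_1$ this gives $\mathcal N\ge c\nu\eta$. ∎

## 3 Randomized Newton descent

We show that a bounded number of orthogonal steps halves the residual, while keeping it exactly Gaussian.

### 3.1 One round

Let $\mathcal G_j$ be generated by the map $\hat A$, the point $x_0$ and the steps $v_0,\dots,v_{j-1}$. Suppose that given $\mathcal G_j$ we have $r_j\sim N(0,\Sigma_j)$, with $\Sigma_j$ known. For a covariance $\Gamma_j$ with $A_j\Gamma_jA_j^T\preceq\Sigma_j$, draw
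$$v_j\sim N\big(-\Gamma_jA_j^T\Sigma_j^{-1}r_j,\ \ \Gamma_j-\Gamma_jA_j^T\Sigma_j^{-1}A_j\Gamma_j\big).\tag{4}$$
Computing covariances shows that, given $\mathcal G_j$, the vectors $v_j$ and $r_j+A_jv_j$ are independent and centered. Their covariances are $\Gamma_j$ and $\Sigma_j'=\Sigma_j-A_j\Gamma_jA_j^T$. By (2), the hypothesis holds again at step $j+1$, with $\Sigma_{j+1}=\Sigma_j'+\operatorname{Cov}y_j$.

A *round at level $t$* consists of $m$ such steps, where $m$ is a constant. It starts from a unit vector, and its active rows satisfy $d_lt\le1/m$. Its initial covariance is $\Lambda+\Delta$, where $\Lambda\succeq0$ and $10^{-5}t^2I\preceq\Delta\preceq2t^2I$. We put $h=t/(10\sqrt m)$ and use
$$\Gamma_j=(mA_j^T\Delta^{-1}A_j+\lambda_jI)^{-1}.$$
Here $\lambda_j$ is the largest power of two for which $\operatorname{tr}\Gamma_j\ge h/2$. Thus $\operatorname{tr}\Gamma_j\le h$.

**Proposition 3.1.** *For every $C_0$ there is an $m$ with the following property. Let $K$ be large, and at least the excess of rows over columns of the matrices $A_j$. Outside an event of probability $e^{-cK}$, if all $\lambda_j$ lie in $[K/(C_0h),\,C_0K/h]$, then:*

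1. *$h/4\le|v_j|^2\le2h$ and $\Sigma_j'\succeq ct^2I$ at each step;*
2. *the final covariance is $\Lambda+\Delta'$, with $10^{-4}t^2I\preceq\Delta'\preceq\frac14t^2I$.*

We then say that the round *succeeds*.

*Proof.* The bounds on $|v_j|$ follow from (G1), since $\|\Gamma_j\|\le C_0h/K$. They keep $|x_j|^{2d_l}\le2$ in the active rows.

Put $B_j=\sqrt m\,\Delta^{-1/2}A_j$ and $P_j=(I+B_jB_j^T/\lambda_j)^{-1}$. Then $A_j\Gamma_jA_j^T=\frac1m\Delta^{1/2}(I-P_j)\Delta^{1/2}$. So (4) is well defined, $\Sigma'_j\succeq ct^2I$, and
$$\Delta'=\Delta^{1/2}\Big(\frac1m\sum_jP_j\Big)\Delta^{1/2}+\sum_j\operatorname{Cov}y_j.$$
The last sum lies between $t^2/6400$ and $t^2/25$. It remains to show that $\|\sum P_j\|\le m/10$. We have $\|\sum P_j\|\le\max_i\sum_j\|P_j^{1/2}P_i^{1/2}\|$. So it suffices to find $m_0$, independent of $m$, such that
$$\|P_j^{1/2}P_i^{1/2}\|\le1/20\quad\text{for }j-i\ge m_0.\tag{5}$$

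Condition on the matrices up to $A_i$ and on the steps before $v_i$. Since $\operatorname{tr}P_i\le(C_0+1)K$, the eigenvectors of $P_i$ with eigenvalue above $40^{-2}$ span a space of dimension $O(K)$. Inequality (5) follows if $u^TP_ju\le80^{-2}$ for all $u$ in a $\frac12$-net of its unit sphere. This net has $e^{O(K)}$ points.

Fix such a $u$. There are boundedly many admissible sequences $\lambda_i,\dots,\lambda_j$, so we may also fix one and study the process that uses it. Write $a_l=B_l^Tu$, $\bar B_l=(I-uu^T)B_l$ and $\bar\Gamma_l=(\bar B_l^T\bar B_l+\lambda_lI)^{-1}$. Then
$$u^TP_ju=(1+a_j^T\bar\Gamma_ja_j)^{-1},$$
and $\operatorname{tr}\bar\Gamma_j\ge h/2$ on the event of interest. The density of $N(0,\Gamma_l)$ at $v_l$ depends on $a_l$ only through the factor
$$(1+a_l^T\bar\Gamma_la_l)^{1/2}\exp\big(-\tfrac12\langle a_l,v_l\rangle^2\big).$$

Now condition on the steps before $v_j$, on the matrices $\bar B_l$, and on the components along these steps of the increments of $a_l$. The remaining components have a Gaussian law reweighted by $\sqrt Q$, where $Q\ge0$ is a polynomial of degree at most $2m$. Equivalence of Gaussian moments [16] gives $\mathbb EQ\le C^m(\mathbb E\sqrt Q)^2$. So an event of Gaussian probability $a$ has conditional probability at most $C^m\sqrt a$.

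Under the Gaussian law, $a_j$ has covariance at least $(j-i)I/(1600h)$. By (G1), the probability that $u^TP_ju>80^{-2}$ is at most $C^m(C/(j-i))^{K/8C_0}$. For large $m_0$ this outweighs the size of the net. ∎

### 3.2 The descent

The descent runs through the levels $t=\frac1{2m},\frac1{4m},\dots$, with $4m^2$ rounds at each. A row is activated as soon as $d_lt\le1/m$. Its value is then independent of the past and of $\hat A$. Its variance $d_l^{-2}\in[m^2t^2,4m^2t^2]$ is entered in the diagonal matrix $\Lambda$.

Before each round we move $\min(\Lambda,t^2I)$ from $\Lambda$ to $\Delta$. After each round we rescale the point to unit length. Thus $\Lambda=0$ at the end of each level.

**Proposition 3.2.** *Let the last level $t_1$ satisfy $n^{-O(1)}\le t_1\le1/(mD)$. Suppose that $K_*=\max(p-q,\,nt_1)$ is at least $C(\log^3n+(q-p)_+)$. Then the descent has $T=O(\log n)$ steps, and all its rounds succeed with probability $1-e^{-cK_*}$. In that case $\langle x_T,x_0\rangle\ge2c_0$, for an absolute $c_0>0$.*

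*Proof.* At each level, apply Lemma 2.2 to the active rows of $\hat A(x)$, with $s=10^{\pm4}h$. We have $K(s)\asymp K(h)\ge cK_*$. A net of $e^{O(\log^2n)}$ points makes the conclusion uniform over unit vectors $x\in\mathbb R^{T+1}$. Hence $\lambda_j\asymp K(h)/h$, with constants independent of $m$. This fixes $C_0$, and then $m$. The last claim holds because $\sum|v_j|^2=O(1)$. ∎

Since $x_0$ is uniform, there is $c_1>0$ such that every fixed subspace $W$ of dimension at most $c_1n$ satisfies
$$\operatorname{Prob}(|P_Wx_0|>c_0)\le e^{-c_1n}.\tag{6}$$
Outside this event, a successful descent ends at distance at least $c_0$ from $W$.

## 4 Systems of small degree

**Theorem 4.1.** *If $D\le\log^{25}n$, a randomized algorithm of cost $N^{O(1)}$ finds an approximate zero of a Gaussian system, except with probability $e^{-\log^{25}n}$.*

Put $R=\lceil\log^{26}n\rceil$ and $\ell=\log\log n$. We choose $K_1,\dots,K_5$ in this order, each a sufficiently large power of $\log n$. The symbol $L_i$ denotes a power of $\log n$ that may change from line to line and depends only on $K_1,\dots,K_i$. An event is *overwhelming* if it fails with probability at most $e^{-R^2}$.

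### 4.1 A run

A *batch* consists of $R$ paths, called *runs*. Each takes place in the orthogonal complement $\mathcal E$ of the span $Z_0$ of the preceding ones. A run has three parts.

**Early steps.** Perform the descent to a level $t_1\asymp K_1/n$, reaching $x_{T_1}$.

For every step of the run, let $\tilde e_j$ be the unit vector in the plane of $x_j$ and $e_j$ that is orthogonal to $x_{j+1}$ and has $\langle\tilde e_j,e_j\rangle>0$. Let $Z$ be spanned by $Z_0$ and these vectors, so that $x_T^\perp=Z\oplus E^\perp$. Let $\delta$ be the diagonal operator on $Z$ equal to $1$ on $Z_0$ and to $\delta_j=|v_j|$ on $\tilde e_j$.

We call *old* the directions of $Z_0$ and those of the steps at levels at least $K_5/n$. The other $O(\ell)$ directions are *recent*. Let $\Omega$ be the restriction of $\mathrm D\Phi(x_{T_1})$ to the old directions. Let $\pi$ be an orthogonal projection with $\pi\Omega=0$, whose kernel has dimension equal to their number. Put $\bar r=\mathbb E[r_{T_1}\mid\mathcal G_{T_1},\Omega]$. This is a Gaussian conditional mean, computed by linear algebra.

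**Late steps.** Add $\Omega$ to the conditioning. Continue the descent, without rescaling, with the residual $\pi(r_j-\bar r)$ and the matrices $\pi A_j$. Stop at a level $t_2\asymp\ell^4/\nu^2$, and let $x_*$ be the normalized point reached.

**Final steps.** Put $\theta_0=1$, $\theta_{i+1}=\theta_i^2/2$ and $\varepsilon_i=t_2\theta_i$. Let $S$ be minimal with $\vartheta:=\theta_{S-1}\le1/K_4$. Put $\eta=C_1\nu t_2$, with $C_1$ a large constant. This part of the run takes as input vectors $\xi_0,\dots,\xi_S\in\mathbb R^n$, called *offsets*.

For $i=0,\dots,S$, let $y$ be the vector $y_{j-1}$ produced by the preceding step, or the current residual if $i=0$. By diagonalizing a quadratic form, find a subspace of maximal dimension on which $|\pi A_jv|\ge\eta|v|$. Let $v_j$ minimize $|\pi(y+\varepsilon_i\xi_i+A_jv)|$ on it. The remainder is $\rho_i=\Pi_i(y+\varepsilon_i\xi_i)$, for an orthogonal projection $\Pi_i$.

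The last vector $v_T$ is computed but not added to the path. Summing (2) gives
$$\pi\Big(\Phi(x_T)+\sum_i\varepsilon_i\xi_i+A_Tv_T\Big)=\pi\bar r+\sum_i\rho_i.\tag{7}$$
The path depends on $\xi_i$ only through $(I-\Pi_i)\xi_i$. In the lemmas below, the offsets are independent standard Gaussian vectors.

**Lemma 4.2.** *Given the preceding runs, the following hold with probability $1-o(1)$. All rounds succeed, and $\operatorname{Cov}(\bar r\mid\mathcal G_{T_1})\preceq L_1K_5^{-c}n^{-2}I$. The $i$th final step satisfies*
$$c\varepsilon_{i+1}\le|v_j|^2\le\varepsilon_{i+1},\qquad\operatorname{rank}\Pi_i\le C\ell^4,\qquad|\Pi_iy|\le C\ell^2\varepsilon_i.$$

*Proof.* Proposition 3.2 covers the early steps.

Given $\mathcal G_{T_1}$, the residuals at the recent early steps form a Gaussian Markov chain. At level $t$, each has covariance at most $Ct^2I$, and at least $ct^2I$ given its successor. So each link has maximal correlation at most $1-c$. Given its first term, the chain is independent of $\Omega$. Indeed, the later terms of $\Phi$ enter $\Omega$ only through derivatives orthogonal to the path, and these are independent of the $y_j$. The correlation of $\Omega$ and $r_{T_1}$ is therefore at most $(K_1/K_5)^c$. This bounds $\bar r$ and leaves $r_{T_1}-\bar r$ with an admissible covariance.

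Next fix the lengths of the remaining steps. On $E_{T_1}^\perp$, write $\pi\hat A(x_j)=M+Y$, where $Y$ collects the terms that involve $e_{T_1-1}$ or a later direction. The matrix $Y$ is independent of $M$ and $\pi$, and has variance $\asymp t_1$. Lemma 2.2 gives (3) for both $M$ and $M+Y$ when $L_0\le\nu\eta\le\sqrt n$. Lemma 2.3, with $k=\ell^3$, extends it to $\nu\eta\ge C\ell^3$. The same then holds for $\pi A_j$, by interlacing.

In fact the lengths are random. But given $\hat A$ and a successful past, each $|v_j|^2$ has density at most $L_5n$, and it ranges over $[0,L_1/n]$. So the failure probability $L_1e^{-\ell^3}$ is multiplied by at most $L_5^{O(\ell)}=e^{O(\ell^2)}$.

Proposition 3.1 now applies to the late rounds, with $K=\nu^2h$. In a final step, (3) shows that $\Pi_i$ has rank $O(\nu\eta)$. It also shows that the least squares operator, whose norm is at most $1/\eta$, has squared Frobenius norm $\asymp\nu/\eta$. We conclude with (G1). ∎

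From now on we work on this event.

### 4.2 Norms adapted to the Jacobian

Put $H=\hat A(x_{T-1})$, and define
$$\|w\|_+^2=w^T(I+nH^TH)^{1/2}w,\qquad\|b\|_-^2=b^T(I+nHH^T)^{-1/2}b.$$
Let $V_k$ and $U_k$ be the right and left singular spaces of the $k$ smallest singular values of $H$, with the cokernel included in $U_k$. By (3), the $k$th smallest singular value is within a factor $L_0$ of $k/\sqrt n$ for $L_0\le k\le K_3$. Also by (3), the inverse square roots of $I+nH^TH$ and $I+nHH^T$ have trace at most $L_0$.

Consequently, a vector that is centered Gaussian given $H$, with covariance at most $\sigma^2I$, has $\|\cdot\|_-\le L_0\sigma$. A standard Gaussian $k$-linear map independent of $H$ has Hilbert–Schmidt norm at most $L_0^k$ from $\|\cdot\|_+$ to $\|\cdot\|_-$.

We prove such estimates for a fixed candidate value of the step lengths, and for fixed points of $E\oplus Z_0$ in frame coordinates. At the price of a factor $L_0$, each holds with overwhelming probability, simultaneously on a net of mesh $n^{-C}$. Such a net has only $e^{O(R\log^2n)}$ points. We define $H$ at the nearest candidate and ignore the resulting errors, which are $O(n^{-10})$.

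We often use the Gaussian regression
$$\hat A(x')=\Theta\hat A(x)+\Xi.\tag{8}$$
Here $\Theta$ is diagonal, with entries $(\langle x',x\rangle/|x|^2)^{d_l-1}$. The matrix $\Xi$ is independent of $\hat A(x)$ and has independent entries of variance at most $C|x-x'|^2$. If $x=x_j$ and $x'\in E_j$ with $j<T$, then $\Xi$ is also independent of $H$. Since $|Hw|\le C\|w\|_+$, it follows from (8) that $\|\hat A(x)\|_{+\to-}\le L_0$.

Put $V=V_{K_3}$ and $\|e\|_*=\sup\{\langle e,w\rangle: w\perp V,\ \|w\|_+\le1\}$.

**Lemma 4.3.** *With overwhelming probability:*

1. *$\|\Phi\|_-\le L_0$ on the unit ball of $Z_0\oplus E_{T_1}$;*
2. *$\|e\|_*\le L_0K_3^{-1/2}|P_Ve|$ for all $e$ in the span of the early steps.*

*Proof.* For an early step at level $t$, put $\hat A_j=\hat A(x_j/|x_j|)$ and $Q_j=nI+\hat A_j^T\hat A_j/t^2$. The number $\lambda_j$ is within a factor $L_0$ of $n$, and a row can be inactive only if $t\ge1/L_0$. So $\Gamma_j$ is within a factor $L_0$ of the inverse of $Q_j|_{E_j^\perp}$. That inverse is $Q_j^{-1}$ minus a positive semidefinite matrix of rank at most $T$. Moreover $\operatorname{tr}Q_j^{-1}\le L_0t$, by (3).

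(1) In formula (1), write $\hat A(x_{|j})=\Theta\hat A_j+\Xi$. Given $\mathcal G_j$, the vector $I_j\hat A(x_{|j})v_j$ is centered Gaussian, with covariance at most $L_0(t^2I+I_j\Xi Q_j^{-1}\Xi^TI_j)$. As $\Xi$ is independent of $Q_j$ and $H$, its $\|\cdot\|_-$ norm is at most $L_0\sqrt t$. This bounds the sum in (1). The term $\hat\Phi^\circ(x,0)$ is Gaussian and independent of $H$.

For $z\in Z_0$ and $x\in\mathcal E$, write
$$\Phi(z+x)=\Phi(x)+\Phi_0(z)+\Phi_1(z)x+\Phi_2(z,x),$$
where $\Phi_2$ has degree at least two in $x$. In frame coordinates, $\Phi_2$ is Gaussian and independent of $H$. The terms $\Phi_0$ and $\Phi_1$ are fixed before the run. By (G5), their Euclidean norms are at most $L_0\sqrt n$.

By rotation invariance, $x_0$, each early $e_j$ and each right singular vector of $H$ is uniform on the sphere of $\mathcal E$ and independent of $HH^T$. So $\Phi_1(z)$ maps it to a vector with $\|\cdot\|_-\le L_0$. In particular $\|\Phi_1(z)\|_{+\to-}\le L_0$.

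Finally write $H=\Theta G$, with $\Theta$ diagonal and $G$ standard Gaussian. The formula $X^{-1/2}=c\int_0^\infty(X+s^2)^{-1}ds$ bounds $\|b\|_-$ by a constant times the analogous norm of $\Theta^{-1}b$ built from $G$. That norm has an orthogonally invariant law. Hence $\|\Phi_0(z)\|_-\le L_0|\Phi_0(z)|/\sqrt n$.

(2) Put $k=\min(K_3,\lfloor nt\rfloor)$. The inverse of the compression of $Q_j^{-1}$ to $V_k$ is the compression of $nI+t^{-2}\hat A_j^TP\hat A_j$. Here $0\preceq P\preceq I$ depends only on $\hat A_j|_{V_k^\perp}$, and $\operatorname{tr}P\le L_0nt$. Regressing $\hat A_j$ on $H$ and using (G2), we bound this matrix by $L_0n$.

Hence, given $\mathcal G_j$, the covariance of $\sqrt nP_Vv_j$ is at most $L_0$ and has at least $k/2$ eigenvalues above $1/L_0$. This vector therefore has squared norm at least $k/L_0$. Its projection onto the span of its predecessors has squared norm at most $L_0$. Since $k\ge cK_1$, the normalized vectors $P_Vv_j$ have Gram matrix at least $\frac12I$. It remains to note that
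$$\|v_j\|_*^2\le L_0\min(1/n,\ t/K_3)\le L_0k/(nK_3).\qquad∎$$

### 4.3 The directions already used

Let $J_0:Z\oplus E^\perp\to\mathbb R^n$ equal $\Omega$ on the old directions and $\mathrm D\Phi(x_T)$ on the others. Put $c_j=J_0\tilde e_j$. Because the steps are randomized, they do not reveal these columns completely.

**Lemma 4.4.** *Given $\mathcal G_{T_1}$, the old columns $c_j/\delta_j$ are jointly Gaussian, with covariance at least $I/L_0$. The same holds for the recent columns, given $\mathcal G_T$ and $\Omega$.*

*Proof.* By (4), the polynomial $\hat\Phi^\circ(\cdot,0)$ is conditionally Gaussian. Consider its precision form at a shift $\psi$, which in the second case must leave $\Omega$ unchanged. The prior contributes at most $D^2\|\psi\|^2$. A descent step at level $t$ contributes at most $C|I_j\psi(x_j)|^2/t^2$, because $\Sigma_j'\succeq ct^2I$. A final step contributes at most the squared change of $y$ divided by $\varepsilon_i^2$.

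It suffices to produce any prescribed unit change of $(c_j/\delta_j)_j$ by a shift of precision at most $L_0$. Work in one row, of degree $d$, activated at step $a$. Put $\beta_j=\langle e_j,x_T\rangle/\langle x_a,x_T\rangle$, which is $\asymp\delta_j$ for $j\ge a$. Define
$$\psi_j(x)=\begin{cases}\delta_j\langle x_a,x\rangle^{d-1}\langle\tilde e_j,x\rangle,&j<a,\\[2pt]\langle x_a,x\rangle^{d-2}\big(\langle e_j,x\rangle^2-\beta_j^2\langle x_a,x\rangle^2\big),&j\ge a.\end{cases}$$
These involve no deleted monomial. At $x_i$, for $i\ge a$, the value of $\psi_j$ is zero if $i>j$ and is $O(\delta_j^2)$ otherwise. So each $\psi_j$ has precision at most $L_0$.

We have $d\sum_{j\ge a}\delta_j^2\le C$, and hence $\langle x_a,x_T\rangle^d\ge c$. Differentiating shows that $\psi_j$ changes $c_j/\delta_j$ by an amount $\asymp1$ and leaves the later columns unchanged. It changes each earlier $c_i/\delta_i$ by $O(d\delta_j^2)$ if $j\ge a$, and not at all if $j<a$. The inverse of this triangular matrix has bounded entries, which proves the claim. For the old columns, use the same argument with the path stopped at $T_1$. ∎

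Put $\omega=\max(\delta,n^{-1/2})$. On $Z_0\oplus E\oplus E^\perp$ we use the norm $\|\cdot\|_X$ that is Euclidean on the first two summands and equals $\|\cdot\|_+$ on the third.

**Lemma 4.5.** *With overwhelming probability:*

1. *for all $w$ and all old $z$, we have $\|\Omega z\|_-\le L_0|\delta z|$ and*
$$\|w\|_++\sqrt n|\delta z|\le L_2\big(|w|+\sqrt n\|Hw+\Omega z\|_-\big);\tag{9}$$
2. *$\|v_j\|_++\sqrt n\|A_jv_j\|_-\le L_2|v_j|$ for $T_1\le j\le T$;*
3. *$\|\mathrm D^k\Phi(x)\|_{X\to-}\le k!\,L_2^k$ for $x\in E$ with $|x|\le|x_T|$, and $\|J_0z\|_-\le L_2|\omega z|$ for $z\in Z$.*

*Proof.* (1) By Lemma 4.3(1) and (G5), an old column $c_j$ differs from $\mathrm D\Phi(x_j/|x_j|)e_j$ by at most $L_0\delta_j$. When all rows are active, the latter vector has norm at most $L_0\delta_j$, because $A_j\Gamma_jA_j^T\preceq Ct^2I$. Otherwise $\delta_j\ge1/L_0$ and there is nothing more to prove. This gives the upper bound.

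Let $U=U_{K_2}$, and fix a unit vector $z\in Z_0$. In the rows of degree at least three, $\Omega z$ is a Gaussian vector independent of $U$. In the quadratic rows it equals $\Phi_1(z)x_{T_1}$. There $x_{T_1}$ is uniform and independent of $U$. As in Lemma 2.1, $\Phi_1(z)$ is a restriction, of codimension at most $L_0$, of a Gaussian matrix independent of $U$.

So $|P_U\Omega z|$ has mean square at least $K_2/L_0$. It is an $L_0$-Lipschitz function of $\sqrt n\,x_{T_1}$ and of standard Gaussians. By concentration and a net, $P_U\Omega$ has least singular value at least $1$ on $Z_0$. Apply Lemma 4.4 and (G1) to the other old columns, projected onto the complement in $U$ of $P_U\Omega Z_0$. We get $|\delta z|\le L_2|P_U\Omega z|$ for all old $z$.

Inequality (9) follows, because $|P_UHw|\le L_2|w|/\sqrt n$ and $\|w\|_+^2\le|w|^2+n\|Hw\|_-^2$.

(2) Write $b=\pi A_jv_j=A_jv_j+\Omega z$. This vector is centered Gaussian given $\hat A$ and the past, with standard deviation at most $L_1|v_j|/\sqrt n$ in each direction. Part (1) holds equally for $\hat A(x_j)$ and its own norms. It gives $|\delta z|\le L_2|v_j|/\sqrt n$, and hence the bound on $\|A_jv_j\|_-$.

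Now regress: $\hat A(x_j)=\Theta H+\Xi$. Both $\|\Theta-I\|$ and the variances of $\Xi$ are at most $L_1/n$. By (G2), the block of $\sqrt n\,\Xi$ from $V_{K_2}^\perp$ to $U_{K_2}^\perp$ has norm at most $L_1K_2^{-1/2}$ from $\|\cdot\|_+$ to $\|\cdot\|_-$. The same block of $\sqrt nH$ has an inverse of norm at most $2$. Therefore $\|v_j\|_+\le L_2(|v_j|+\sqrt n\|A_jv_j\|_-)$.

(3) By (2), the terms $\hat A(x_{|j})e_j$ and $\Phi_1(z)e_j$ are now bounded by $L_2$ for every $j$. So the sum in (1), $\hat A(x)w$, $\Phi_0$ and $\Phi_1$ are bounded by $L_2$ on the ball, and (G5) bounds their derivatives. The remaining terms are Gaussian and independent of $H$, so the Hilbert–Schmidt bound applies. The recent columns are then bounded as the old ones were, using (2). ∎

### 4.4 An $\alpha$-estimate

For $u=z+w\in Z\oplus E^\perp$, put $\|u\|_\omega=\|w\|_++\sqrt n|\omega z|$. This norm dominates $\|\cdot\|_X$.

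**Lemma 4.6.** *With probability $1-o(1)$, we have $\|J_0^{-1}\|_{-\to\omega}\le L_3\sqrt n/\vartheta$.*

*Proof.* On $E^\perp$ we have $J_0=H+Y$, where $Y=Y_{T-1}$ satisfies $\sqrt n\|Y\|_{+\to-}\le L_0\vartheta$. The matrix $Y$ is independent of $H$ and of the columns $c_j$.

Apply (G3) and Lemma 4.4 to an orthonormal basis of $U_{K_3}$. With probability $1-o(1)$ given the preceding runs, if $\Omega$ is injective, then every unit $b\in U_{K_3}$ has a preimage $z+w$ with
$$\delta_{T-1}|w|+|\delta z_{\rm recent}|\le L_3.$$
Since $\delta\ge\vartheta\omega/L_0$, this gives $|w|+\sqrt n|\omega z_{\rm recent}|\le L_3\sqrt n/\vartheta$. Insert this in (9), use Lemma 4.5(3), and absorb the term in $Y$. We obtain the claimed bound on $U_{K_3}$.

Next we show that $\|e\|_*\le|P_Ve|$ on the span of all the steps. Write $e=e'+e''$, with $e'$ in the early span and $e''$ in the span of the other steps. Lemma 4.3(2) gives
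$$\|e\|_*\le L_0K_3^{-1/2}(|P_Ve|+|e''|).$$
Lemma 4.5(2) gives
$$|e''|^2=\langle e,e''\rangle\le(|P_Ve|+L_2\|e\|_*)\,|e''|.$$
These imply the claim for large $K_3$. By duality, every $w_0\perp V$ can be moved into $E^\perp$ by adding a vector of $V$ of length at most $\|w_0\|_+$.

Hence every $b$ can be written as $Hw+b'$, with $w\in E^\perp$ and $b'\in U_{K_3}$, where $\|w\|_+\le L_3\sqrt n\|b\|_-$ and $|b'|\le L_3\|b\|_-$. Then
$$J_0^{-1}b=w+J_0^{-1}b'-J_0^{-1}Yw.$$
Since $\|Yw\|_-\le\frac12\|b\|_-$, the lemma follows. ∎

Call a run *sound* if all the estimates of §§4.1–4.4 hold for it.

**Proposition 4.7.** *Suppose a run is sound and $|\rho_i|\le\vartheta^3/n$ for all $i$. Let $G_0,\dots,G_S$ be independent Gaussian systems, conditioned on $G_i(x_*)=\xi_i$. Then* Refine *accepts $x_T$ for $\Psi=\Phi+\sum\varepsilon_iG_i$, with overwhelming probability.*

*Proof.* Each $G_i$ is the sum of $(\xi_{i,l}\langle x_*,\cdot\rangle^{d_l})_l$ and a centered Gaussian system that is independent of the run and vanishes at $x_*$. So in our norms, $\sum\varepsilon_iG_i(x_T)$ is within $L_2n^{-3/2}$ of $\sum\varepsilon_i\xi_i$. Its derivative on $x_T^\perp$ is at most $L_2/n$, and its higher derivatives obey Lemma 4.5(3).

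Let $J=\mathrm D\Psi(x_T)|_{x_T^\perp}$. We have $|x_T-x_{T_1}|\le L_1/\sqrt n$, and $\sqrt n\,\omega\ge c\sqrt{K_5}$ on the old directions. Hence $\|J-J_0\|_{\omega\to-}\le L_2/\sqrt{nK_5}$. So $J$ satisfies Lemma 4.6 too, and in the norm $\|\cdot\|_X$,
$$\gamma(\Psi,x_T)\le L_3\sqrt n/\vartheta.$$

By (7), $\Psi(x_T)+A_Tv_T=\Omega z+b$, with $\|b\|_-\le L_0\vartheta^3/n$. By (2) and Lemma 4.5(2), the left-hand side has norm at most $L_2/n$. So (9) gives $|\delta z|\le L_2/n$.

Thus $\Psi(x_T)=J_0u+b$ with $u=z-v_T$, where $\|u\|_\omega\le L_2/\sqrt n$ and $\|u\|_X\le L_2\vartheta^2/\sqrt n$. It follows that
$$\beta(\Psi,x_T)\le\|u\|_X+\big\|J^{-1}\big(b+(J_0-J)u\big)\big\|_X\le L_3\vartheta^2/\sqrt n.$$
Therefore $\alpha\le L_3\vartheta\le1/100$. ∎

*Proof of Theorem 4.1.* After a known rescaling of its rows, the input has the law of $\Psi=\Phi+\sum\varepsilon_iG_i$. We sample the summands from their conditional law.

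We perform $\lceil\sqrt n\,\rceil$ independent batches on $\Phi$, with simulated Gaussian offsets. These batches do not depend on the $G_i$. For every run we then repeat the final steps with $\xi_i=G_i(x_*)$, and call Refine.

Fix $\Phi$ and a run up to $x_*$. Let $\mathcal L$ be the set of offsets for which Refine accepts with conditional probability at least $1-e^{-R}$. The components $\Pi_i\xi_i$ are independent of the path. By Lemma 4.2, they make all $|\rho_i|\le\vartheta^3/n$ with probability $e^{-\ell^{O(1)}}$. So if the run is sound with conditional probability at least $10^{-4}$, then $\mathcal L$ has Gaussian measure at least some $\varpi=e^{-\ell^{O(1)}}$. Call such a run *promising*.

In a batch, the events that have probability $1-o(1)$ are determined by the explored terms, and their bounds hold given the preceding runs. The other events are overwhelming. So at least $3R/4$ runs are sound, except with probability $e^{-R}$. More than $R/4$ runs are sound but not promising with probability at most $2^R10^{-R}$. Thus we may assume that every batch has $R/2$ promising runs.

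Let $W$ be the span of the points $x_*$ of the earlier batches. By (6), we may assume that $|P_Wx_0|\le c_0$ for each run of the current batch. Its points $x_*$ are orthonormal. The tensors $(x_0-P_Wx_0)\otimes x_*^{\otimes(d-1)}$ are mutually orthogonal, and orthogonal to $W^{\otimes d}$. For a promising run, this tensor has inner product at least $c_0$ with its own $x_*^{\otimes d}$, and zero with the others.

So, given the earlier batches, the true offsets of the promising runs have covariance at least $c_0^2I$. Write them as $\sqrt{1-c_0^2}\,g'+c_0g$. Here $g'$ and $g$ are standard Gaussian, and $g$ is independent of $g'$ and of the past.

By the lower bound in (G4), a promising run has its offsets in $\mathcal L$ with probability at least $\varpi^C$ over $g$, unless its part of $g'$ lies in a set of measure $\varpi$. These parts are independent within a batch. Since $\varpi^C=n^{-o(1)}$, the total probability of failure is at most
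$$n\big(e^{-R}+\varpi^{R/2}\big)+(1-\varpi^C)^{\sqrt n}\le e^{-\log^{25}n}.\qquad∎$$

## 5 Trading time for probability

We now solve all but $k$ of the equations, and repeat until the other $k$ happen to be nearly satisfied. The point is that very few systems resist this.

**Theorem 5.1.** *For every $A$ there is $C$ with the following property. Let $k$ be even, with $\log^{20}n\le k\le n^{0.6}$. Then $n^{Ck}$ independent trials, each of cost $N^{O(1)}$, find an approximate zero of a Gaussian system, except with probability $e^{-k^{7/4}}+n^{-An}$.*

### 5.1 A Gaussian system on a spread measure

For a probability measure $\mu$ on the sphere, put $\varrho(\mu)=\|\int xx^Td\mu\|$. Let $n'=n^{0.99}$.

**Lemma 5.2.** *There are finitely many probability measures $\mu_i\le ne^{n'}\mu$, and weights $a_i\ge0$ of total at least $1-1/n$, such that $\sum a_i\mu_i\le\mu$. If $m_i$ is the mean of $\mu_i$, then*
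$$\int e^{\langle b,x-m_i\rangle}d\mu_i\le e^{|b|^2/4n'}\quad\text{for all }b.$$

*Proof.* Let $\mu'$ be the part of $\mu$ not yet used. Choose $m$ to maximize the mass of $e^{-n'|x-m|^2}\mu'$, and remove this measure from $\mu'$. Comparison with $m=0$ shows that it carries a fraction at least $e^{-n'}$ of $\mu'$. Comparison with $m+b/2n'$ gives the displayed inequality, which forces $m$ to be the mean. Repeat while the remaining mass exceeds $1/n$. ∎

Let $G$ be a Gaussian system with $k$ rows. Write $\nabla G(x)=\operatorname{diag}(d_l^{-1/2})\,\mathrm DG(x)|_{x^\perp}$. This is a standard Gaussian matrix, independent of $G(x)$.

**Proposition 5.3.** *There is $\varepsilon>0$ such that the following holds for each fixed $\theta\in(0,\varepsilon)$. For each $x$, let $V_x\subseteq x^\perp$ have dimension at most $2k/3$, and let $|b_x|\le2\sqrt k$. Suppose that $\varrho(\mu)\le\varrho$ with $\varrho\ge n^{-0.49}$. Suppose also that the $c_0$-neighborhood of every line has $\mu$-measure at most $e^{-c_1n/2}$.*

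*Then, except with probability $\exp(-k/(\varrho\log^3n))$, there is a probability measure $\mu'\le e^{Ck}\mu$ such that:*

1. *$\varrho(\mu')\le(1+C/\log n)\varrho$;*
2. *$\mu'$-almost everywhere, $|b_x+G(x)|\le2\theta\sqrt k$, and the singular values of $\nabla G(x)|_{V_x}$ lie in $[\varepsilon\sqrt k,\sqrt k/\varepsilon]$.*

*Proof.* We first obtain the conclusion with probability $\frac12$, and with the tighter bounds $\theta\sqrt k$ and $[2\varepsilon\sqrt k,\sqrt k/2\varepsilon]$.

Fix a measure $\mu_i$ from Lemma 5.2. Write $G=G'+G''$, where $G''$ collects the terms of degree at least two in $m_i^\perp$. Consider points $x,x'$ at distance at least $c_0$ from $\mathbb Rm_i$. Let $a$ and $b$ be the inner products of their components along $m_i$ and orthogonal to it. A row of $G''$ has covariance
$$(a+b)^d-a^d-da^{d-1}b.$$
So its variances are at least $c_0^4$. As $|a|\le1-c_0^2$, its correlations are at most $Cb^2$, uniformly in $d$.

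Let $\mathcal A_x$ be the event $|b_x+G(x)|\le\theta\sqrt k$. Its probability is at most $(C\theta)^k$. Its conditional probability given $G'$ is at least $(c\theta)^k$, provided $|G'(x)|\le2\sqrt k$ and $x$ is as above. In that case put
$$w_x=\mathbf 1_{\mathcal A_x}/\operatorname{Prob}(\mathcal A_x\mid G'),$$
and otherwise put $w_x=0$. By (G4), $\mathbb E\,w_xw_{x'}\le e^{Ckb^2}$.

Under $\mu_i\otimes\mu_i$, both $b$ and $\langle x-m_i,x'-m_i\rangle$ are subgaussian with variance $O(1/n')$. Hence $Z_i=\int w_x\,d\mu_i$ satisfies
$$\mathbb EZ_i\ge1-e^{-ck},\qquad\mathbb EZ_i^2\le1+Ck/n',$$
and moreover
$$\mathbb E\Big\|\int w_x(x-m_i)(x-m_i)^Td\mu_i\Big\|_F^2\le C/n'.$$

By (G2), the singular values violate their bounds with probability at most $(C\varepsilon)^{k/3}$, independently of $\mathcal A_x$. The points where this happens have expected weight at most $(C/c)^k(C\varepsilon)^{k/3}$. We choose $\varepsilon$, independently of $\theta$, to make this at most $e^{-k}$.

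Start from $\sum a_iw\mu_i$, and remove these points and all indices with $Z_i>1+1/\log n$. The mass left is $1-O(1/\log n)$ with probability $1-o(1)$. We have $\sum a_im_im_i^T\preceq\varrho I$, and
$$xx^T\preceq(1+1/\log n)\,m_im_i^T+(1+\log n)(x-m_i)(x-m_i)^T.$$
So after normalization we have the required measure, with probability at least $\frac12$.

Now let $s=k/(\varrho\log^3n)$. By Gaussian isoperimetry, except with probability $e^{-s}$ we can write $G=G^0+g$, where $G^0$ admits such a measure $\mu^0$ and $\|g\|^2\le2s$.

View each row of $g$ as a symmetric tensor. The quantity $|g(x)|^2+\|\nabla g(x)\|_F^2$ is the squared norm of the terms of degree at least $d-1$ in the direction $x$. It is at most twice the squared norm of the contraction of $g$ with $x$. So its $\mu^0$-average is at most $C\varrho s$.

Remove the points where it exceeds $\theta^2k$. They have mass $O(\log^{-3}n)$, and the remaining points satisfy (2) for $G$. ∎

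### 5.2 Proof of Theorem 5.1

Set the last $k/2$ variables to zero and ignore the last $k$ equations. A trial performs $R=\lfloor ck/\log n\rfloor$ mutually orthogonal descents, down to a level $t_1\asymp n^{-a-3}$. It then calls Refine, for the whole system, at each end point. The constant $a$ is chosen below.

For a point $x$, consider the Jacobian of the first $n-k$ equations, on the tangent directions in the remaining variables. Let $V_x$ be spanned by its right singular vectors with singular value below $n^{-2}$, including the kernel. Call a descent *good* if its end point satisfies
$$|f_l(x)|\le n^{-a}\ \ (l\le n-k),\qquad\langle x,x_0\rangle\ge2c_0,\qquad\dim V_x\le2k/3.$$
Given the preceding descents, each is good with probability $1-e^{-ck}$. The first two conditions follow from Proposition 3.2, as $p-q\ge k/3$. The third follows from (G2) applied to $\hat A$, a net, and interlacing.

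So half of the descents of a trial are good, except with probability $e^{-ck^2/\log n}$. By Markov's inequality, outside a set of systems of about the same probability, a randomly chosen descent is good with probability at least $\frac14$.

Fix such a system of $n-k$ equations, and let $\mu$ be the law of the end point of a good descent. The end points within a trial are orthonormal, so $\varrho(\mu)\le4/R$. By (6), the $c_0$-neighborhood of any subspace of dimension at most $c_1n$ has measure at most $4e^{-c_1n}$.

**The ignored equations.** Write their restriction as $\sum_{i\le I}\sigma_iG_i$, with independent Gaussian $G_i$. Take $\sigma_i$ proportional to $\theta^i$, where $\theta=\varepsilon^2/3$, and $I=O(\log n)$ with $\sigma_I\le n^{-a-1}$.

Apply Proposition 5.3 to $G_0,G_1,\dots$ in turn, with $b_x=\sigma_i^{-1}\sum_{j<i}\sigma_jG_j(x)$. Throughout, we may take $\varrho\le C(\log n/k+n^{-0.49})$. So the failure probabilities add up to at most $e^{-ck^{1.8}}$.

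We obtain a measure $\mu'\le n^{Ck}\mu$ on which all $n$ equations are at most $n^{-a}$. On it, the Jacobian of the last $k$ equations has least singular value at least $1$ on $V_x$. By (G5), we may assume $\sup|F|\le n$. The first $n-k/2$ tangent columns of $\mathrm DF(x)$ then have least singular value at least $n^{-8}$.

**The remaining columns.** The derivatives $B(x)$ in the last $k/2$ variables are Gaussian forms of degrees $d_l-1\ge1$, independent of $\mu'$. Call $x$ *degenerate* if the projection of $B(x)$ onto the cokernel of the other columns has least singular value below $n^{-b}$.

Suppose the degenerate points have $\mu'$-measure at least $\frac12$. Sample $r=\lfloor c_1n\rfloor$ points from $\mu'$. With probability at least $4^{-r}$, all are degenerate and each is at distance at least $c_0$ from the span of its predecessors.

On the other hand, fix a sequence with this last property. Given the earlier values of $B$, the entries of the next one are independent, with variance at least $c_0^2$. By (G3), the next point is degenerate with probability at most $n^{2-b}$. So our supposition has probability at most $(4n^{2-b})^r$. This is below $\frac12n^{-An}$ for a suitable constant $b$.

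At a nondegenerate point, $\|\mathrm DF(x)|_{x^\perp}^{-1}\|\le n^{b+O(1)}$. By (G5), $\alpha(F,x)\le1/100$ there, once $a=2b+O(1)$. A trial therefore succeeds with probability at least $n^{-Ck}/8$. Enlarging $C$ completes the proof. ∎

## 6 Algorithms

### 6.1 An exhaustive method

The algorithm of [1] decides, with $(nD)^{O(n)}$ operations, whether $F$ has a zero on the sphere within a given box. The procedure **Exhaustive** first uses it to decide whether there is a zero at all. If there is, it bisects boxes that contain a zero until Refine accepts the center.

This takes $O(n\log(nD\kappa(F)))$ bisections, where $\kappa$ is the condition number of [7, §4.1]. By [7, §§4.3, 5.3], $\operatorname{Prob}(\kappa\ge t)\le(nD)^{O(n)}/t$. So the cost of Exhaustive has second moment $(nD)^{O(n)}$.

### 6.2 The main algorithm

> **Algorithm RealZero**
>
> **Input.** A system $F\in\mathcal H_{\boldsymbol d}$.
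>
> **Output.** An approximate zero, or "no real zero".
>
> 1. Restrict to the kernel of the linear equations, and update $n$.
> 2. If $D>n^2$, or $n$ is below a fixed constant, go to step 5.
> 3. If $D\le\log^{25}n$, run the algorithm of Theorem 4.1.
> 4. For the powers of two $k$ from $\log^{20}n$ to $n^{0.6}$, run the trials of Theorem 5.1.
> 5. Run Exhaustive.
>
> Stop as soon as Refine accepts a point.

*Proof of Theorem 1.1.* Every answer is certified. Statement (2) is Theorem 5.1 with $k\asymp n^{0.6}$, for which $k^{7/4}\asymp n^{1.05}$.

We bound the expected cost, first allowing Gaussian random numbers. Step 1 leaves a Gaussian system. If $D>n^2$, then $N\ge(D/n)^n\ge D^{n/2}$, so Exhaustive has polynomial expected cost. Assume now that $D\le n^2$.

The first pass of step 4 costs $N^{O(1)}e^{O(\log^{21}n)}$. If $D>\log^{25}n$, this is $N^{O(1)}$. Otherwise that pass is reached with probability at most $e^{-\log^{25}n}$.

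The pass with parameter $2k$ is reached with probability at most $e^{-k^{7/4}}+n^{-An}$, and
$$\sum_kn^{2Ck}\big(e^{-k^{7/4}}+n^{-An}\big)=O(1).$$
Step 5 is reached with probability at most $2n^{-An}$. By the Cauchy–Schwarz inequality, its contribution is bounded when $A$ is a large constant. So the expected cost is $N^{O(1)}$.

It remains to remove the randomness. Steps 3 and 4 comprise at most $2^n$ trials, each of at most $\tau=N^{O(1)}$ operations. Fix all the inputs and random numbers but one. By the Milnor–Thom bound, used as in [3], the outcomes of the trials change at most $2^{n+O(\tau)}$ times as the remaining number varies.

Let $b$ be a sufficiently large power of $N$. From $b$ random bits we can compute, in polynomial time, a number whose distribution function is within $2^{-b/2}$ of the Gaussian one. Replacing the Gaussian numbers by these, one at a time, changes each failure probability by at most $2^{-b/4}$.

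Finally, take as random bits the binary digits, beyond the $b$th, of the coefficient of $X_0^{d_1}$ in $f_1$. Up to $O(2^{-b})$ in total variation, these digits are uniform and independent of the truncated system. For given bits, the outcomes are constant on each interval of length $2^{-b}$ for this coefficient, with at most $2^{n+O(\tau)}$ exceptions. So using the system's own digits changes each failure probability by at most another $2^{-b/4}$. Both errors are smaller than $n^{-An}$, and the bound on the expected cost stands. ∎

*Proof of Corollary 1.2.* If $D>n^2$ or $n$ is bounded, use [1]. Otherwise, homogenize the $q+s$ polynomials and append $n-q-s$ random Gaussian quadrics. Run steps 3 and 4 on the resulting square system, with all random numbers obtained as above.

If a point is accepted, the square system has a regular real zero, which almost surely is not at infinity. By the inverse function theorem, some nearby point satisfies the $q$ equations and makes the other $s$ polynomials positive. So the set is nonempty.

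No point is accepted with probability $O(n^{-An})$. In that case we decide emptiness with the algorithm of [1], at cost $n^{O(n)}$. ∎
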